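\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,mathtools,enumerate}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathbf P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cI}{\mathcal I}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\curl}{curl}

\title[Rough compressible Euler flows in bounded domains]{Rough solutions of the compressible Euler equations\\ in bounded domains}
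\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the non-isentropic compressible Euler equations in a smooth bounded domain $\Omega\subset\R^d$, $d=2,3$, with an impermeable wall. Energy methods require data in $H^s$ with $s>\frac d2+1$. We show that this threshold can be crossed in the presence of a wall. The problem is locally well-posed in $H^s(\Omega)$ for $\frac{13}6<s<\frac52$ if $d=3$, and for $\frac{11}6<s<2$ if $d=2$, provided that the initial vorticity and entropy gradient are H\"older continuous with some positive exponent. The data may be large and supersonic, their gradient may be unbounded at the wall, and no assumption is made on the shape of $\Omega$. The proof removes the nonlinear Neumann datum of the pressure and reflects its wave equation in normal geodesic coordinates. The resulting Lipschitz metric is handled by Littlewood--Paley analysis and Strichartz estimates with loss.
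\end{abstract}

\maketitle

\section{Introduction}

Fix $d\in\{2,3\}$ and a bounded connected open set $\Omega\subset\R^d$ with $C^\infty$ boundary and outer unit normal $n$. An inviscid gas enclosed in $\Omega$ obeys the \emph{compressible Euler equations}
\begin{equation}\label{E}
\left\{\begin{array}{rcll}
a\,D_tp+\diver u&=&0&\text{in }\Omega\times(0,T)\\[1mm]
\rho\,D_tu+\nabla p&=&0&\text{in }\Omega\times(0,T)\\[1mm]
D_tS&=&0&\text{in }\Omega\times(0,T)\\[1mm]
u\cdot n&=&0&\text{on }\partial\Omega\times(0,T),
\end{array}\right.
\end{equation}
where $D_t=\partial_t+u\cdot\nabla$. The unknown $U=(p,u,S)$ consists of the \emph{pressure}, the \emph{velocity} and the \emph{entropy}. The density $\rho=\rho(p,S)$ is a given smooth function on an open set $\cO\subset\R^2$, with $\rho>0$ and $\partial_p\rho>0$. We have set $a=\partial_p\rho/\rho$, and $c=(a\rho)^{-1/2}$ is the speed of sound. Throughout, $\nabla$ is the spatial gradient and $\partial=(\partial_t,\nabla)$.

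\subsection{The wave equation for the pressure}
Extend $n$ smoothly to $\overline\Omega$. Since $u\cdot\nabla$ is tangential on the wall, there we have $n\cdot D_tu=-u\otimes u:\nabla n$. Using also $D_t\diver u=\diver D_tu-\partial_iu^j\partial_ju^i$, we find that a regular solution of \eqref{E} satisfies
\begin{equation}\label{wave}
\left\{\begin{array}{rcll}
D_t(aD_tp)-\diver(\rho^{-1}\nabla p)&=&\partial_iu^j\partial_ju^i&\text{in }\Omega\\[1mm]
\partial_np&=&\Phi(U)\coloneqq\rho\,u\otimes u:\nabla n&\text{on }\partial\Omega.
\end{array}\right.
\end{equation}
For $a=0$ and $\rho=1$ this is the Neumann problem for the incompressible pressure. The boundary relation makes sense in $H^s$ as soon as $s>\frac32$, so the initial datum has to satisfy
\begin{equation}\label{comp}
u_0\cdot n=0\quad\text{and}\quad\partial_np_0=\Phi(U_0)\qquad\text{on }\partial\Omega.
\end{equation}

The rest of the solution is transported. Let $\omega=\curl u$ be the matrix $\omega_{ij}=\partial_iu^j-\partial_ju^i$, and let $Y=(\omega,\nabla S)$. Then
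\begin{equation}\label{transport}
\begin{split}
D_t\omega_{ij}&=\partial_ju^k\omega_{ki}-\partial_iu^k\omega_{kj}+\rho^{-2}\partial_S\rho\,(\partial_iS\,\partial_jp-\partial_jS\,\partial_ip),\\
D_t\partial_iS&=-\partial_iu^k\partial_kS.
\end{split}
\end{equation}
The right-hand sides are bilinear in $\nabla U$ and $Y$, with coefficients depending smoothly on $U$.

\subsection{Previous results}
The local theory for \eqref{E} started with the barotropic results of Ebin \cite{Eb} and Agemi \cite{Ag}. Schochet \cite{Sc} proved local existence for the full system in $H^m(\Omega)$, with $m\ge3$ an integer, and Beir\~ao da Veiga \cite{BdV} proved continuous dependence in the same spaces. These are energy methods. They control $\|\nabla U\|_{L^\infty}$ by Sobolev embedding, and so cannot go below $s=\frac d2+1$.

Without a boundary, dispersion allows one to do better. For quasilinear wave equations this was shown by Bahouri and Chemin \cite{BC} and by Tataru \cite{Ta}, who reached $s>\frac{13}6$ in $\R^3$ and $s>\frac{11}6$ in $\R^2$. After a further improvement by Klainerman and Rodnianski \cite{KR}, Smith and Tataru \cite{ST} obtained $s>2$ and $s>\frac74$, respectively. Lindblad's examples \cite{Li} rule out $s=2$ in $\R^3$.

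Rough Euler flows with vorticity in $\R^3$ were first treated by Disconzi, Luo, Mazzone and Speck \cite{DLMS} and by Q.~Wang \cite{Wa}. They allow any $s>2$, provided that the vorticity belongs at least to $H^{2+}$. Andersson and Zhang \cite{AZ} lowered this requirement to $\omega_0\in H^2$ for isentropic flows, and Zhang \cite{Zh} reached $s>\frac74$ in $\R^2$ under additional assumptions on $\omega_0$.

To our knowledge, it has remained open whether \eqref{E} can be solved for \emph{any} $s<\frac d2+1$ in the presence of a wall. The whole-space proofs rely on the regularity of the acoustic null hypersurfaces, which is destroyed by grazing and multiply reflected rays. Even for smooth metrics, the Euclidean Strichartz estimates fail in general domains, as shown by Ivanovici \cite{Iv}. Blair, Smith and Sogge \cite{BSS} proved them in a smaller range, but for smooth time-independent metrics and homogeneous boundary conditions. Neither assumption holds for \eqref{wave}. The closest nonlinear result that we know is due to Burq and Schippa \cite{BuS}. It concerns small solutions of the two-dimensional Maxwell system with Kerr nonlinearity in a domain, for $s>\frac{11}6$. For liquids with a free surface, the recent theory of Luo and Zhang \cite{LZ} requires $s>3$ in three dimensions.

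\subsection{Main result}
Set
\[
s_2=\frac{11}6,\qquad s_3=\frac{13}6,\qquad\text{and fix}\qquad s_d<s<\frac d2+1,\qquad0<\alpha<s-s_d.
\]
Given a compact set $\cK\subset\cO$ and $M\ge1$, let $\cD$ be the set of all $U_0\in H^s(\Omega)$ which satisfy \eqref{comp} and
\[
(p_0,S_0)(\overline\Omega)\subset\cK,\qquad\|U_0\|_{H^s(\Omega)}+\|(\curl u_0,\nabla S_0)\|_{C^\alpha(\Omega)}\le M.
\]
We give $\cD$ the topology of $H^s(\Omega)$.

\begin{theorem}\label{t:main}
There are $T,C>0$, depending only on $\Omega,\rho,s,\alpha,\cK$ and $M$, with the following properties.
\begin{enumerate}[(i)]
\item For every $U_0\in\cD$, problem \eqref{E} has a solution $U\in C([0,T];H^s)\cap C^1([0,T];H^{s-1})$ with $U(0)=U_0$, and
\begin{equation}\label{main_est}
\|U\|_{L^\infty H^s}+\|(\curl u,\nabla S)\|_{L^\infty C^\alpha}+\|\partial U\|_{L^2C^\alpha}\le C.
\end{equation}
\item It is the only solution with this datum which is continuous on $[0,T]\times\overline\Omega$ and has $\nabla U\in L^1L^\infty$.
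\item The map $U_0\mapsto U$ is continuous from $\cD$ to $C([0,T];H^s)$, and it is Lipschitz for the norms of $L^2$ and $L^\infty L^2$.
\end{enumerate}
\end{theorem}

For irrotational isentropic data the H\"older assumption is void. The data need not be Lipschitz. For instance, let $y$ be normal geodesic coordinates centred at a point of the wall, let $\chi$ be a small radial bump function, and let $s-\frac d2<\lambda<1$. Then $u_0=0$, $S_0=\bar S$, $p_0=\bar p+\chi(y)|y|^\lambda$ is an admissible datum with a cusp on the wall. By \eqref{main_est}, the solution is $C^{1,\alpha}$ up to the boundary at almost every time.

The proof also controls the lifespan of classical solutions.

\begin{corollary}\label{c:cont}
Let $U$ be a maximal $H^3$ solution of \eqref{E}, as given by Theorem~\ref{t:schochet} below, with finite lifespan $T^*$. If $(p,S)$ stays in a compact subset of $\cO$, then
\[
\limsup_{t\to T^*}\big(\|U(t)\|_{H^s}+\|(\curl u,\nabla S)(t)\|_{C^\alpha}\big)=\infty.
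\]
\end{corollary}

Our starting point is the method by which De Rosa, Latocca and Stefani \cite{DLS} proved the double H\"older regularity of the incompressible pressure. They subtract a corrector carrying the datum $u\otimes u:\nabla n$, and reflect the equation in normal geodesic coordinates, with odd normal velocity and even tangential velocity. They then split the resulting Lipschitz metric, at each frequency, into a smooth part and a remainder. We apply this scheme to the hyperbolic problem \eqref{wave}. The condition $u\cdot n=0$ says precisely that the reflected acoustic metric has no jump. Tataru's estimates only involve the $L^1L^\infty$ norm of its gradient, which is the quantity that we need to control anyway. Doubling across the boundary has been used earlier for dispersive estimates, see \cite{An,SS,BSS,BuS}. The combination of Strichartz estimates for the sound waves with Schauder estimates for the vorticity goes back to \cite{DLMS}.

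Three further difficulties have to be addressed.
\begin{itemize}
\item The corrector now depends on time, and $\partial_t^2\Phi(U)$ is too rough to have a trace. We therefore lift $\Phi(U)$ by an operator acting on its values inside $\Omega$.
\item For $d=3$ we need $s>2$, while a general Lipschitz metric only propagates $H^2$. We differentiate the reflected equation and estimate the error on each side of the wall separately. This is done in $H^{s-2}$, a space which allows jumps because $s<\frac52$.
\item The data must be regularized within a nonlinear constraint, without spoiling the H\"older norm of the vorticity.
\end{itemize}

\subsection{Plan of the paper}
Section~\ref{s:prelim} collects the tools and reduces Theorem~\ref{t:main} to an a priori estimate, Theorem~\ref{t:apriori}. Section~\ref{s:linear} contains the linear estimates that require no boundary condition. In Section~\ref{s:part1} we turn \eqref{wave} into equations on $\R^d$, and in Section~\ref{s:part2} we prove the a priori estimate. Section~\ref{s:final} comments on the result.

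\section{Preliminaries}\label{s:prelim}

\subsection{Function spaces and Littlewood--Paley analysis}\label{s:spaces}
The letters $N,N'$ denote dyadic integers, and $1=\sum_N\PP_N$ is an inhomogeneous Littlewood--Paley decomposition in the space variable. We write $f_N=\PP_Nf$ and $\|f\|_{C^\sigma_*}=\sup_NN^\sigma\|f_N\|_{L^\infty}$. For $0<\sigma<1$ this is the H\"older norm.

For $\sigma\in\R$, the space $H^\sigma(\Omega)$ consists of the restrictions of elements of $H^\sigma(\R^d)$. We fix a linear extension operator $\mathsf e$ which is bounded on all these spaces and on $C^{1,\alpha}$, see \cite{Ry}. On a time interval $[0,T]$ we set
\[
X_m=\bigcap_{j=0}^mC^j([0,T];H^{m-j}).
\]

The following standard estimates hold on $\Omega$ and on the half-space $\R^d_+$, for $\beta>0$. They follow from Stein's extension theorem and Bony's decomposition, see \cite[Chapter 2]{BCD}.
\begin{align}
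\|fg\|_{H^\beta}&\lesssim\|f\|_{L^\infty}\|g\|_{H^\beta}+\|g\|_{L^\infty}\|f\|_{H^\beta},\label{P1}\\
\|f\nabla g\|_{H^\beta}&\lesssim\|f\|_{L^\infty}\|g\|_{H^{\beta+1}}+\|g\|_{L^\infty}\|f\|_{H^{\beta+1}},\label{P2}\\
\|fg\|_{H^\beta}&\lesssim\|f\|_{H^{7/4}}\|g\|_{H^\beta}\qquad\text{if }\beta\le\tfrac74.\label{P3}
\end{align}
The exponent $\frac74$ is just a convenient number between $\frac d2$ and $s_d$. We also use Moser's estimate $\|G(x,U)\|_{H^\beta(\Omega)}\lesssim1+\|U\|_{H^\beta(\Omega)}$, for smooth $G$ and for $U$ with values in a fixed compact set. By real interpolation, for $0<\sigma<\sigma'$,
\begin{equation}\label{sum}
\Big\|\sum_kf^k\Big\|_{H^\sigma}^2\lesssim\sum_k\Big(2^{k\sigma}\|f^k\|_{L^2}+2^{k(\sigma-\sigma')}\|f^k\|_{H^{\sigma'}}\Big)^2.
\end{equation}

Finally, we recall how reflections from $\R^d_+$ to $\R^d$ act. For $0\le\beta<\frac12$, the even and the odd extension are both bounded on $H^\beta$. For $\frac12<\beta\le1$, the even one is bounded on $H^\beta$, and the odd one is bounded on the subspace of functions with zero trace.

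\subsection{Elliptic estimates and a lifting operator}
If $u\in H^1(\Omega)$ and $u\cdot n=0$ on $\partial\Omega$, elliptic regularity \cite{ADN,BB} and interpolation give, for $\sigma\ge1$,
\begin{align}
\|u\|_{H^\sigma}&\lesssim\|\diver u\|_{H^{\sigma-1}}+\|\curl u\|_{H^{\sigma-1}}+\|u\|_{L^2},\label{dc1}\\
\|u\|_{C^{1,\alpha}}&\lesssim\|\diver u\|_{C^\alpha}+\|\curl u\|_{C^\alpha}+\|u\|_{L^2}.\label{dc2}
\end{align}
The Leray projector $\mathbb P$ onto divergence-free tangent fields is bounded on $H^\sigma(\Omega)$ for all $\sigma\ge0$, and $\curl\mathbb Pu=\curl u$. Let $\Delta_{\rm Neu}$ be the Neumann Laplacian. The domain of $(1-\Delta_{\rm Neu})^{\sigma/2}$ is $H^\sigma$ for $0\le\sigma<\frac32$, and it is $\{f\in H^\sigma:\partial_nf=0\}$ for $\frac32<\sigma<\frac72$, with equivalent norms \cite{Gr}.

The next operator lifts Neumann data, but it is also defined on functions that have no trace.

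\begin{lemma}[Lifting]\label{l:lift}
There is a linear operator $\cR$, bounded from $H^\sigma(\Omega)$ to $H^{\sigma+1}(\Omega)$ for every $\sigma>-1$, such that for $f\in H^\sigma(\Omega)$ with $\sigma>\frac12$ we have
\[
\cR f=0\quad\text{and}\quad\partial_n\cR f=f\qquad\text{on }\partial\Omega.
\]
\end{lemma}

\begin{proof}
Choose $\varrho\in C^\infty(\overline\Omega)$ with $\varrho=0$ and $\partial_n\varrho=1$ on $\partial\Omega$, and set
\[
\cR f=\sum_NN^{-1}\sin(N\varrho)\,\PP_N\mathsf ef\qquad\text{in }\Omega.
\]
For each integer $m\ge0$, the $H^m(\Omega)$ norm of the $N$-th term is $\lesssim N^{m-1}\|\PP_N\mathsf ef\|_{L^2}$. By \eqref{sum}, the series converges in $H^{\sigma+1}$ with the required bound. If $\sigma>\frac12$ we may take traces term by term. The $N$-th term vanishes on $\partial\Omega$, and its normal derivative there is $\PP_N\mathsf ef$.
\end{proof}

\subsection{Two known results on hyperbolic equations}
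Given a datum $U_0\in H^3(\Omega)$, the equations express $\partial_t^jU(0)$ in terms of $U_0$. We call $U_0$ \emph{fully compatible} if $\partial_t^ju(0)\cdot n=0$ on $\partial\Omega$ for $j=0,1,2$. The conditions with $j=0,1$ are \eqref{comp}.

\begin{theorem}[Schochet \cite{Sc}, see also \cite{BdV}]\label{t:schochet}
Let $U_0\in H^3(\Omega)$ be fully compatible, with $(p_0,S_0)$ taking values in a compact subset of $\cO$. Then \eqref{E} has a unique solution $U\in X_3$ with datum $U_0$ on an interval $[0,T]$, where $T>0$ is bounded below in terms of $\|U_0\|_{H^3}$ and of that compact set.
\end{theorem}

Let $v$ be a vector field and $h$ a field of symmetric matrices, both depending on time, such that
\begin{equation}\label{hyp}
|v|\le K,\qquad K^{-1}I\le h\le KI.
\end{equation}
We associate with them the wave operator
\begin{equation}\label{L}
L=\partial_t^2+2v^i\partial_i\partial_t-(h^{ij}-v^iv^j)\partial_i\partial_j\eqqcolon\partial_t^2-b^{i\nu}\partial_i\partial_\nu.
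\end{equation}
Here $1\le i,j\le d$, $0\le\nu\le d$ and $\partial_0=\partial_t$. The operator is uniformly hyperbolic and the slices $\{t=\mathrm{const}\}$ are uniformly spacelike, however large $v$ is. The next statement is the dyadic form of Tataru's estimate, rescaled from the unit interval to an interval $J$.

\begin{theorem}[Tataru \cite{Ta}, see also {\cite[Section 4]{AIT}}]\label{t:tataru}
Let $v,h$ be smooth on $J\times\R^d$, satisfy \eqref{hyp}, and assume that
\[
\|\partial b\|_{L^1(J;L^\infty)}+|J|\,\|\partial^2b\|_{L^1(J;L^\infty)}\le K.
\]
Let $2<\fq<\infty$ and $\frac2\fp+\frac{d-1}\fq=\frac{d-1}2$. If the spatial Fourier transform of $f$ is supported in $\{\frac N2\le|\xi|\le2N\}$, then
\[
\|\partial f\|_{L^\fp(J;L^\fq)}\le C(K,\fq)\,N^{\frac d2-\frac d\fq-\frac1\fp}\big(\|\partial f\|_{L^\infty(J;L^2)}+\|Lf\|_{L^1(J;L^2)}\big).
\]
\end{theorem}

\subsection{Reduction to regular solutions}
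Fix $s<s'<\frac d2+1$ and set $\delta=s'-s$. Fix also $\delta_0>0$ such that the closed $2\delta_0$-neighbourhood $\cK'$ of $\cK$ lies in $\cO$.

\begin{lemma}[Approximation of the data]\label{l:approx}
There are $k_0$ and $M'\ge M$ such that each $U_0\in\cD$ has approximations $U_0^k\in C^\infty(\overline\Omega)$, $k\ge k_0$, with the following properties.
\begin{enumerate}[(1)]
\item $U_0^k$ is fully compatible, $(p_0^k,S_0^k)$ takes values within distance $\delta_0$ of $\cK$, and
\[
\|U_0^k\|_{H^s}+\|(\curl u_0^k,\nabla S_0^k)\|_{C^\alpha}\le M'.
\]
\item The numbers
\[
c_k=2^{ks}\|U_0^k-U_0\|_{L^2}+2^{-k\delta}\big(1+\|U_0^k\|_{H^{s'}}\big)
\]
satisfy $\sum_{k\ge m}c_k^2\to0$ as $m\to\infty$, uniformly for $U_0$ in any compact subset of $\cD$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f$ and $f^k$ be functions depending on $U_0$. We say that $(f^k)$ is a \emph{good approximation} of $f$ if the following holds: $\|f^k\|_{H^s}$ and the $\ell^2$ norm of the sequence
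\[
2^{ks}\|f^k-f\|_{L^2}+2^{-k\delta}\|f^k\|_{H^{s'}}
\]
are bounded uniformly on $\cD$, and the $\ell^2$ tails of this sequence tend to $0$ uniformly on compact subsets of $\cD$.

\smallskip
\textit{Step 1: linear smoothing.} Set
\[
J_kf=\sum_{N\le2^k}(\PP_N\mathsf ef)|_\Omega,\qquad\Pi_k=\mathbf 1_{[0,4^k]}(-\Delta_{\rm Neu}).
\]
Both operators produce functions in $C^\infty(\overline\Omega)$, and $\partial_n\Pi_kf=0$. Write
\[
p_0=q+\cR\Phi(U_0),\qquad u_0=w+\nabla\phi,\qquad w=\mathbb Pu_0,\qquad\int_\Omega\phi=0.
\]
By \eqref{comp} we have $\partial_nq=\partial_n\phi=0$. The functions $q,w,S_0,\Phi(U_0)\in H^s$ and $\phi\in H^{s+1}$ are bounded and depend continuously on $U_0\in\cD$. Moreover, $w$ is bounded in $C^{1,\alpha}$ by \eqref{dc2}. Define
\[
q^k=\Pi_kq,\qquad u^k=\mathbb PJ_kw+\nabla\Pi_k\phi,\qquad S^k=J_kS_0,\qquad\hat p^k=q^k+\cR J_k\Phi(U_0).
\]
By Schur's test,
\[
\sum_k\big(2^{ks}\|J_kf-f\|_{L^2}+2^{-k\delta}\|J_kf\|_{H^{s'}}\big)^2\lesssim\|f\|_{H^s}^2.
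\]
Since $\frac32<s<s'+1<\frac72$, the spectral theorem gives the same bound for $\Pi_kq$, and the analogous bound one derivative higher for $\Pi_k\phi$. A bounded sublinear map into $\ell^2$ has uniformly small tails on compact sets. Hence $q^k$ is a good approximation of $q$, and $\hat U^k=(\hat p^k,u^k,S^k)$ is a good approximation of $U_0$. In addition $u^k\cdot n=0$, while $\curl u^k=\curl J_kw$ and $\nabla S^k$ are bounded in $C^\alpha$.

By interpolation, a good approximation converges in $H^{7/4}\subset L^\infty$, uniformly on $\cD$. Thus all the nonlinear expressions below are defined for $k\ge k_0$, if $k_0$ is large enough.

\smallskip
\textit{Step 2: the Neumann condition.} Set $p^k=q^k+\cR\Phi(\hat U^k)$ and $V^k=(p^k,u^k,S^k)$. Then
\[
\|p^k-p_0\|_{L^2}\lesssim\|q^k-q\|_{L^2}+\|\hat U^k-U_0\|_{L^2},\qquad\|p^k\|_{H^\sigma}\lesssim1+\|q^k\|_{H^\sigma}+\|\hat U^k\|_{H^\sigma}
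\]
for $\sigma\in\{s,s'\}$. So $V^k$ is a smooth good approximation of $U_0$. On $\partial\Omega$ we have $p^k=q^k=\hat p^k$, and therefore $\partial_np^k=\Phi(\hat U^k)=\Phi(V^k)$. Thus $V^k$ satisfies \eqref{comp}.

\smallskip
\textit{Step 3: the last condition.} Near the wall, let $r$ be the distance from $\partial\Omega$ and $\pi$ the projection onto $\partial\Omega$. Let $\eta\in C_c^\infty(\R)$ equal $1$ near $0$. For $f\in C^\infty(\partial\Omega)$ and small $\eps>0$, set
\[
\phi_\eps=\tfrac16r^3\eta(r/\eps)\,f\circ\pi.
\]
On $\partial\Omega$ we have $\nabla\phi_\eps=0$, $\nabla^2\phi_\eps=0$ and $\partial_n\Delta\phi_\eps=-f$. Replace $u^k$ by $u^k+\nabla\phi_\eps$. This changes neither the vorticity nor the boundary values of $V^k$ and $\nabla V^k$, so \eqref{comp} still holds. The equations give
\[
\partial_t^2u=-\partial_tu\cdot\nabla u-u\cdot\nabla\partial_tu-\partial_t(\rho^{-1})\nabla p+\rho^{-1}\nabla\big(u\cdot\nabla p+a^{-1}\diver u\big).
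\]
On the wall the first three terms do not change, because $u\cdot\nabla$ is tangential. Hence $\partial_t^2u(0)\cdot n$ changes by $c^2\partial_n\Delta\phi_\eps=-c^2f$, and we choose $f$ so that it becomes zero. Finally,
\[
\|\nabla\phi_\eps\|_{H^{s'}}\le C(f)\,\eps^{\frac52-s'}
\]
and $s'<\frac52$, so we can choose $\eps$ such that this norm is at most $2^{-3k}$. The modified $V^k$ is the required $U_0^k$.
\end{proof}

For a solution $U$ we write
\[
E_\sigma(t)=1+\|U(t)\|_{H^\sigma},\qquad\Lambda(t)=1+\|\nabla U(t)\|_{L^\infty}.
\]
Theorem~\ref{t:main} rests on the following estimate.

\begin{theorem}[A priori estimate]\label{t:apriori}
Let $T\le1\le K$, and let $U\in X_3$ solve \eqref{E} on $[0,T]$, with
\begin{equation}\label{H}
(p,S)\in\cK',\qquad\sup_{[0,T]}\|U\|_{H^{7/4}}\le K,\qquad\int_0^T\Lambda\le K.
\end{equation}
Then, for every $\sigma\in(s_d,\frac d2+1)\cup\{3\}$,
\begin{equation}\label{apriori1}
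\sup_{[0,T]}E_\sigma\le C\,E_\sigma(0),
\end{equation}
where $C$ depends only on $\Omega,\rho,\cK',K$ and $\sigma$. If $\|U(0)\|_{H^s}+\|Y(0)\|_{C^\alpha}\le M'$, then also
\begin{equation}\label{apriori2}
\|Y\|_{L^\infty C^\alpha}+\|\partial U\|_{L^2C^\alpha}\le C',
\end{equation}
where $C'$ depends only on $\Omega,\rho,\cK',K,s,\alpha$ and $M'$.
\end{theorem}

We also need the classical estimate for differences.

\begin{lemma}[Stability]\label{l:stab}
Let $U,U'$ be solutions of \eqref{E} which are continuous on $[0,T]\times\overline\Omega$ and have $\nabla U,\nabla U'\in L^1L^\infty$. Then $\|U-U'\|_{L^\infty L^2}\le C\|U(0)-U'(0)\|_{L^2}$, where $C$ depends on these $L^1L^\infty$ norms and on a compact set containing the values of $U$ and $U'$.
\end{lemma}

\begin{proof}
Let $A=\operatorname{diag}(a,\rho I,1)$, evaluated at $U$, and let $W=U-U'=(W_p,W_u,W_S)$. Subtracting the equations gives
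\[
|A\,D_tW+(\diver W_u,\nabla W_p,0)|\lesssim|\nabla U'|\,|W|.
\]
Multiply by $W$ and integrate. There is no boundary term, since $u\cdot n=W_u\cdot n=0$. As $|\partial A|\lesssim|\nabla U|$, we obtain
\[
\frac d{dt}\int_\Omega AW\cdot W\lesssim(\|\nabla U\|_{L^\infty}+\|\nabla U'\|_{L^\infty})\int_\Omega AW\cdot W,
\]
and Gronwall's inequality applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main} and Corollary~\ref{c:cont}]
We follow the method of Bona and Smith, in the frequency envelope form described in \cite{IT}.

\smallskip
\textit{Step 1: a common lifespan.} Let $V_0\in H^3$ be any datum with property (1) of Lemma~\ref{l:approx}, and let $V$ be its maximal solution, defined on $[0,T^*)$. Take $K=M'+1$. Let $T_1>0$ be the supremum of the times $t<\min\{T^*,1\}$ such that $V$ satisfies \eqref{H} on $[0,t]$.

On $[0,T_1)$, Theorem~\ref{t:apriori} bounds $V$ in $L^\infty H^s$ and $\partial V$ in $L^2L^\infty$, independently of $V_0$. By the equations, $\partial_tV$ is also bounded in $L^\infty L^2$. Hence, for $t<T_1$,
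\[
\int_0^t\Lambda\le Ct^{\frac12},\qquad\|V(t)-V_0\|_{L^\infty}+\|V(t)-V_0\|_{H^{7/4}}\le Ct^{1-\frac7{4s}}.
\]
Choose $T<1$ so small that both right-hand sides are at most $\frac12\min\{1,\delta_0\}$ at $t=T$. Suppose that $T_1\le T$. By \eqref{apriori1} with $\sigma=3$, the solution is bounded in $H^3$ on $[0,T_1)$, so $T_1<T^*$ by Theorem~\ref{t:schochet}. Moreover \eqref{H} holds with a strict margin up to $T_1$, and therefore persists beyond $T_1$. This is a contradiction. Thus $V$ exists and satisfies \eqref{H} on $[0,T]$.

In particular, every fully compatible datum in $\cD\cap H^3$ has lifespan greater than $T$. Corollary~\ref{c:cont} follows by restarting the solution at a time close to $T^*$.

\smallskip
\textit{Step 2: existence and uniqueness.} Let $U^k$ be the solution with datum $U_0^k$. By Lemma~\ref{l:stab} and by \eqref{apriori1} with $\sigma=s'$,
\[
2^{ks}\|U^{k+1}-U^k\|_{L^\infty L^2}+2^{-k\delta}\|U^k\|_{L^\infty H^{s'}}\lesssim c_k+c_{k+1}.
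\]
By \eqref{sum}, the sequence $U^k$ converges in $C([0,T];H^s)$ to some $U$, and
\begin{equation}\label{tail}
\|U-U^m\|_{L^\infty H^s}^2\lesssim\sum_{k\ge m}c_k^2.
\end{equation}
The limit solves \eqref{E}, so $\partial_tU\in C([0,T];H^{s-1})$. The bound \eqref{main_est} follows from \eqref{apriori1} and \eqref{apriori2} by lower semicontinuity. Lemma~\ref{l:stab} gives (ii) and the Lipschitz bound in (iii).

\smallskip
\textit{Step 3: continuity.} Let $U_{0,j}\to U_0$ in $\cD$. These data and their limit form a compact set. Let $\eps_m^2$ be the supremum of $\sum_{k\ge m}c_k^2$ over this set, so that $\eps_m\to0$. With the obvious notation,
\[
\|U_j^m-U^m\|_{L^\infty L^2}\lesssim\|U_{0,j}-U_0\|_{L^2}+2^{-ms}\eps_m,\qquad\|U_j^m-U^m\|_{L^\infty H^{s'}}\lesssim2^{m\delta}\eps_m.
\]
Interpolation gives $\limsup_j\|U_j^m-U^m\|_{L^\infty H^s}\lesssim\eps_m$. Together with \eqref{tail}, this yields $\limsup_j\|U_j-U\|_{L^\infty H^s}\lesssim\eps_m$ for every $m$, which proves (iii).
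\end{proof}

It remains to prove Theorem~\ref{t:apriori}.

\section{Linear estimates without boundary conditions}\label{s:linear}

\subsection{Waves with Lipschitz coefficients}
The following proposition is essentially contained in \cite{Ta}. We derive it from Theorem~\ref{t:tataru} in the form that we need. The splitting of the coefficients is that of Bahouri--Chemin and Tataru, and it plays the role of the splitting into sharp and flat parts in \cite{DLS}.

\begin{prop}\label{p:linear}
Let $T\le1$. Let $v,h$ be Lipschitz on $[0,T]\times\R^d$ and satisfy \eqref{hyp}. Assume that $\ell(t)=1+\|\partial(v,h)(t)\|_{L^\infty}$ satisfies $\int_0^T\ell\le K$. Let $0\le\beta\le1$, and let $f\in X_2(\R^d)$ with $Lf\in L^1H^\beta$. Then
\begin{equation}\label{energy}
\|\partial f(t)\|_{H^\beta}\lesssim\|\partial f(0)\|_{H^\beta}+\int_0^t\|Lf\|_{H^\beta}.
\end{equation}
If $0<\beta<1$ and $\kappa>s_d-1$, then also
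\begin{equation}\label{strich}
\|\partial f\|_{L^2C_*^{\beta-\kappa}}\lesssim\|\partial f(0)\|_{H^\beta}+\|Lf\|_{L^1H^\beta}.
\end{equation}
The constants depend only on $K,\beta$ and $\kappa$.
\end{prop}

\begin{proof}
\textit{Step 1: the cases $\beta=0,1$.} With $D=\partial_t+v\cdot\nabla$ we have
\[
Lf=D^2f-\diver(h\nabla f)+O(\ell|\partial f|).
\]
Multiplying by $Df$ controls $\int(|Df|^2+h\nabla f\cdot\nabla f)\sim\|\partial f\|_{L^2}^2$, and Gronwall's inequality gives \eqref{energy} for $\beta=0$. Apply this case to the spatial difference quotients of $f$. The additional source term has $L^2$ norm $\lesssim\ell\|\partial f\|_{H^1}$, so Gronwall's inequality gives the case $\beta=1$.

\smallskip
\textit{Step 2: the case $0<\beta<1$.} We have $Lf_N=\PP_NLf+[\PP_N,b^{i\nu}]\partial_i\partial_\nu f$. For any $w\in L^2$,
\[
\|[\PP_N,b]\nabla w_{N'}\|_{L^2}\lesssim\ell\min\{1,N'/N\}\|w_{N'}\|_{L^2}.
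\]
Indeed, for $N'\lesssim N$ this follows from the kernel bound $\|[\PP_N,b]\|_{L^2\to L^2}\lesssim N^{-1}\ell$. For $N'\gg N$ only the frequencies of $b$ of size $N'$ contribute, and they are $O(\ell/N')$ in $L^\infty$. Since $0<\beta<1$, Schur's test gives
\[
\sum_NN^{2\beta}\|Lf_N\|_{L^2}^2\lesssim\|Lf\|_{H^\beta}^2+\ell^2\|\partial f\|_{H^\beta}^2.
\]
Apply Step 1 to each $f_N$, and use the inequalities of Minkowski and Gronwall. We obtain \eqref{energy}, together with
\begin{equation}\label{AN}
A_N\coloneqq\|\partial f_N\|_{L^\infty L^2}+\|Lf_N\|_{L^1L^2}\lesssim N^{-\beta}\big(\|\partial f(0)\|_{H^\beta}+\|Lf\|_{L^1H^\beta}\big).
\end{equation}

\smallskip
\textit{Step 3: dispersion.} Fix $N\ge2$ with $A_N\neq0$. Extend $v$ and $h$ to even $2T$-periodic functions of time, so that $\ell$ has integral at most $2K$ on every interval of length $T$. Let $v^\sharp,h^\sharp$ be their space-time convolutions with a non-negative mollifier at scale $N^{-2/3}$. They still satisfy \eqref{hyp}. Let $L^\sharp$ and $b^\sharp$ be defined from them by \eqref{L}. On $[0,T]$,
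\[
\|\partial b^\sharp\|_{L^1L^\infty}\lesssim1,\qquad\|\partial^2b^\sharp\|_{L^1L^\infty}\lesssim N^{\frac23},\qquad\|b-b^\sharp\|_{L^1L^\infty}\lesssim N^{-\frac23}.
\]
For the second bound we also used $\|\partial v^\sharp\|_{L^\infty}\lesssim N^{2/3}$. The third one implies that $\|L^\sharp f_N\|_{L^1L^2}\lesssim N^{1/3}A_N$. Hence the function
\[
\vartheta(t)=N^{\frac13}+N^{-\frac13}\|\partial^2b^\sharp(t)\|_{L^\infty}+A_N^{-1}\|L^\sharp f_N(t)\|_{L^2}
\]
has integral $O(N^{1/3})$ on $[0,T]$. Split $[0,T]$ into $O(N^{1/3})$ intervals $J$ with $\int_J\vartheta\le1$. On each of them,
\[
|J|\,\|\partial^2b^\sharp\|_{L^1(J;L^\infty)}\le1,\qquad\|L^\sharp f_N\|_{L^1(J;L^2)}\le A_N.
\]
Apply Theorem~\ref{t:tataru} on each $J$, add the $\fp$-th powers, and use Bernstein's inequality. As $\fp>2$, we get
\[
\|\partial f_N\|_{L^2L^\infty}\lesssim\|\partial f_N\|_{L^\fp L^\infty}\lesssim N^{\frac d2-\frac1\fp+\frac1{3\fp}}A_N.
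\]
For $N=1$ this bound follows from Bernstein's inequality alone. As $\fq\to\infty$, we have $\fp\to2$ if $d=3$ and $\fp\to4$ if $d=2$, so the exponent tends to $s_d-1$. Choose $\fq$ such that the exponent is smaller than $\kappa$. Summing over $N$ with the help of \eqref{AN} proves \eqref{strich}.
\end{proof}

\subsection{Transport along a tangent field}
\begin{lemma}\label{l:transport}
Let $u\in C^1([0,T]\times\overline\Omega)$ be tangent to $\partial\Omega$, with $\int_0^T\|\nabla u\|_{L^\infty}\le K$, and let $W\in X_1(\Omega)$. If $Z$ is $H^\beta(\Omega)$ with $0\le\beta\le1$, or $L^\infty(\Omega)$, or $C^\alpha(\Omega)$, then
\[
\|W(t)\|_Z\lesssim\|W(0)\|_Z+\int_0^t\|D_tW\|_Z,
\]
with a constant depending only on $K$, $\Omega$ and $Z$.
\end{lemma}

\begin{proof}
The flow maps of $u$ are diffeomorphisms of $\overline\Omega$ whose bi-Lipschitz constants are bounded in terms of $K$ and $\Omega$. Composition with them is bounded on $L^\infty$, $C^\alpha$, $L^2$ and $H^1$, and hence on $H^\beta$ by interpolation. It suffices to integrate along the flow.
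\end{proof}

\section{Estimates up to the wall, part 1: passing to the whole space}\label{s:part1}

From now on $U$ is as in Theorem~\ref{t:apriori}. In particular $U\in C^1([0,T]\times\overline\Omega)$. Implicit constants may depend on $\Omega,\rho,\cK',K$ and the exponents, but not on $T$ or on other norms of $U$.

Let $\cM_m$ be the set of finite sums of terms
\[
G(x,U)\,\nabla^{k_1}U\cdots\nabla^{k_j}U,\qquad j\ge0,\quad k_i\ge1,\quad k_1+\dots+k_j\le m,
\]
where $G$ is smooth. For $m\ge2$, let $\cM_m'$ be the subset in which every $k_i\le m-1$. By \eqref{E} we have $\partial_tU\in\cM_1$, so $\partial$ maps $\cM_m$ to $\cM_{m+1}$ and $\cM_m'$ to $\cM_{m+1}'$. Below, a symbol such as $\cM_m$ inside a norm stands for any fixed element of the class.

\begin{lemma}[Nonlinear terms]\label{l:nonlin}
For $1<\sigma\le3$ we have
\begin{gather*}
\|\cM_0\|_{H^\sigma}+\|\cM_1\|_{H^{\sigma-1}}\lesssim E_\sigma,\qquad\|\cM_1\|_{L^\infty}\lesssim\Lambda,\qquad\|\cM_2'\|_{H^{\sigma-1}}\lesssim\Lambda E_\sigma,\\
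\|\cM_3\|_{L^2}\lesssim E_3,\qquad\|\cM_4'\|_{L^2}\lesssim\Lambda E_3.
\end{gather*}
\end{lemma}

\begin{proof}
The first line follows from Moser's estimate, \eqref{P2} and \eqref{P1}. Since $U$ is bounded, the Gagliardo--Nirenberg inequality gives $\|\nabla^kU\|_{L^{6/k}}\lesssim E_3^{k/3}$ for $1\le k\le3$, which yields the bound for $\cM_3$. A term of $\cM_4'$ which is not in $\cM_3$ either has a factor $\nabla U$ or is of the form $G\,\nabla^2U\,\nabla^2U$. In the first case we use the bound for $\cM_3$. In the second case we use $\|\nabla^2U\|_{L^4}^2\lesssim\Lambda E_3$.
\end{proof}

\subsection{Subtracting the Neumann datum}
At each time, set
\[
\psi=\cR\Phi(U),\qquad q=p-\psi.
\]
Then $q\in X_3$, and $\partial_nq=0$ on $\partial\Omega$ by \eqref{wave} and Lemma~\ref{l:lift}.

\begin{lemma}[The corrector]\label{l:psi}
For $1<\sigma\le3$ we have
\[
\|\psi\|_{H^{\sigma+1}}+\|\partial_t\psi\|_{H^\sigma}\lesssim E_\sigma,\qquad\|\partial_t^2\psi\|_{H^{\sigma-1}}\lesssim\Lambda E_\sigma,\qquad\|\partial_t^2\psi\|_{H^2}+\|\partial_t^3\psi\|_{H^1}\lesssim E_3.
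\]
In particular, $\psi$ and $\partial\psi$ are bounded in $H^{7/4}$, and hence in $L^\infty$.
\end{lemma}

\begin{proof}
The operator $\cR$ commutes with $\partial_t$, and $\partial_t^j\Phi(U)\in\cM_j$. So the first and the third bound follow from Lemmas~\ref{l:lift} and \ref{l:nonlin}. For the second one, write $\partial_t\Phi(U)=B^j\partial_jU$ with $B^j\in\cM_0$. Then
\[
\partial_t^2\Phi(U)=\partial_j(B^j\partial_tU)+\big(\partial_tB^j\,\partial_jU-\partial_jB^j\,\partial_tU\big).
\]
Here $B^j\partial_tU\in\cM_1$, and the last bracket lies in $\cM_2'$. Hence $\|\partial_t^2\Phi(U)\|_{H^{\sigma-2}}\lesssim\Lambda E_\sigma$. Since $\sigma-2>-1$, Lemma~\ref{l:lift} applies.
\end{proof}

\subsection{Flattening the wall}
Let $r$ be the distance from $\partial\Omega$, and let $\theta$ denote local coordinates of the projection onto $\partial\Omega$. In the normal geodesic coordinates $y=(y^1,\dots,y^d)=(r,\theta)$, the inverse of the Euclidean metric satisfies $g^{11}=1$ and $g^{1j}=0$ for $j\ge2$; see for instance \cite[Section 2.2]{DLS}. We write $u^i$ for the components of $u$ in these coordinates. Then $u^1=0$ on $\{r=0\}$. By \eqref{H} and the embedding $H^{7/4}\subset C^{1/4}$, we have $|u^1|\lesssim r^{1/4}$. We may therefore fix a small $r_0>0$, depending only on $\Omega,\rho,\cK'$ and $K$, such that the coordinates are defined for $r<r_0$ and
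\begin{equation}\label{thin}
|u^1|^2\le\tfrac12\min\{1,c^2\}\qquad\text{for }r<r_0.
\end{equation}

Take a partition of unity on $\overline\Omega$ consisting of one function in $C_c^\infty(\Omega)$ and of finitely many functions $\eta(r)\chi'(\theta)$. Each of the latter is supported in a chart inside $\{r<r_0\}$, and $\eta=1$ near $0$. Let $\chi$ be one of these boundary cutoffs. Choose a cutoff $0\le\zeta\le1$ supported in the same chart, with $\zeta=1$ near the support of $\chi$. On $\R^d_+=\{y^1>0\}$ define
\[
z=\chi q,\qquad v=\zeta\,(u^1,\dots,u^d),\qquad h^{ij}=\zeta c^2g^{ij}+(1-\zeta)\delta^{ij},
\]
and let $L$ be the operator \eqref{L}. Condition \eqref{hyp} holds with a larger constant. Moreover,
\begin{equation}\label{structure}
\partial_1z=v^1=0\ \text{ on }\{y^1=0\},\qquad h^{1j}=0\ \text{ for }j\ge2,\qquad b^{11}\gtrsim1,
\end{equation}
where the last inequality comes from \eqref{thin}. Each $b^{i\nu}$ is the sum of a constant and of an element of $\cM_0$ supported in the chart.

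For the interior cutoff we make the same definitions on $\R^d$, in Cartesian coordinates. In that case \eqref{structure} will not be needed.

\begin{lemma}[The source terms]\label{l:source}
On $\R^d_+$, or on $\R^d$ for the interior cutoff, we have
\begin{align}
\|\partial z\|_{H^{\sigma-1}}&\lesssim E_\sigma,\qquad\|Lz\|_{H^{\sigma-1}}\lesssim\Lambda E_\sigma&&\text{for }1<\sigma\le3,\label{S1}\\
\|L\partial_kz\|_{H^{\sigma-2}}&\lesssim\Lambda E_\sigma&&\text{for }2<\sigma\le3,\ 1\le k\le d,\label{S2}\\
\|\partial^2z\|_{H^1}&\lesssim E_3,\qquad\|L\partial_tz\|_{H^1}\lesssim\Lambda E_3.\label{S3}
\end{align}
\end{lemma}

\begin{proof}
The bounds for $\partial z$ and $\partial^2z$, as well as $\|\partial z\|_{L^\infty}\lesssim\Lambda$, follow from Lemmas~\ref{l:nonlin} and \ref{l:psi}. Expanding \eqref{wave} and dividing by $a$, we get
\[
\partial_t^2p+2u\cdot\nabla\partial_tp+u\otimes u:\nabla^2p-c^2\Delta p\in\cM_2'.
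\]
Near the support of $\chi$, the operator on the left differs from $L$ by first-order terms with coefficients in $\cM_0$. Hence $F_1=L(\chi p)$ belongs to $\cM_2'$, and
\[
Lz=F_1-\chi\partial_t^2\psi+b^{i\nu}\partial_i\partial_\nu(\chi\psi).
\]
The first two terms are bounded in $H^{\sigma-1}$ by Lemmas~\ref{l:nonlin} and \ref{l:psi}. By \eqref{P2}, the third one is bounded by $\|\partial(\chi\psi)\|_{H^\sigma}+\|\partial(\chi\psi)\|_{L^\infty}E_\sigma\lesssim E_\sigma$. This proves \eqref{S1}.

Next, for $0\le\mu\le d$,
\[
L\partial_\mu z=\partial_\mu Lz+(\partial_\mu b^{i\nu})\,\partial_i\partial_\nu z.
\]
Since $\partial b\in\cM_1$, estimate \eqref{P2} gives, for $2<\sigma\le3$,
\[
\|(\partial_\mu b^{i\nu})\,\partial_i\partial_\nu z\|_{H^{\sigma-2}}\lesssim\|\partial b\|_{L^\infty}\|\partial z\|_{H^{\sigma-1}}+\|\partial z\|_{L^\infty}\|\partial b\|_{H^{\sigma-1}}\lesssim\Lambda E_\sigma.
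\]
Together with \eqref{S1}, this proves \eqref{S2}. For \eqref{S3} it remains to bound in $H^1$ the function
\[
\partial_tLz=\partial_tF_1-\chi\partial_t^3\psi+(\partial_tb^{i\nu})\,\partial_i\partial_\nu(\chi\psi)+b^{i\nu}\partial_i\partial_\nu(\chi\partial_t\psi).
\]
The first term and its gradient lie in $\cM_4'$. The second term is $O(E_3)$ by Lemma~\ref{l:psi}, and the third is $O(\Lambda E_3)$ by \eqref{P2}. The fourth is $O(E_3)$ by \eqref{P3} and Lemma~\ref{l:psi}.
\end{proof}

\subsection{Reflection across the wall}
Extend $v^1$ oddly in $y^1$, and extend $v^2,\dots,v^d$ and $h$ evenly. Denote the extensions by $\tilde v,\tilde h$, and the corresponding operator by $\tilde L$. For a scalar function $f$ on $\R^d_+$, we write $\tilde f$ for its even extension.

\begin{lemma}[The reflected equation]\label{l:reflect}
The coefficients $\tilde v,\tilde h$ satisfy the assumptions of Proposition~\ref{p:linear}, with $\ell\lesssim\Lambda$. Let $m\in\{2,3\}$, and let $f\in X_m(\R^d_+)$ satisfy $\partial_1f=0$ on $\{y^1=0\}$. Then
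\[
\tilde f\in X_m(\R^d)\qquad\text{and}\qquad\tilde L\tilde f=\widetilde{Lf}.
\]
\end{lemma}

\begin{proof}
The only coefficient which is extended oddly is $v^1$, and it vanishes on the wall. So $\tilde v$ and $\tilde h$ are Lipschitz, and $\|\partial(\tilde v,\tilde h)\|_{L^\infty}=\|\partial(v,h)\|_{L^\infty}\lesssim\Lambda$.

A derivative of $\tilde f$ is odd exactly when it contains $\partial_1$ an odd number of times. Among the space-time derivatives of order at most $m-1\le2$, the odd ones are $\partial_1f$ and, for $m=3$, $\partial_\nu\partial_1f$ with $\nu\ne1$. All of them have zero trace. So no derivative of order at most $m-1$ jumps across the wall, and $\tilde f\in X_m$.

By \eqref{structure}, the coefficient $\tilde b^{i\nu}$ is odd if exactly one of its indices equals $1$, and it is even otherwise. This is also the parity of $\partial_i\partial_\nu\tilde f$. Hence $\tilde L\tilde f$ is an even $L^2$ function, and it equals $Lf$ on $\R^d_+$.
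\end{proof}

\section{Estimates up to the wall, part 2: the a priori bounds}\label{s:part2}

We now prove Theorem~\ref{t:apriori}. Set
\[
\cI_\sigma(t)=E_\sigma(0)+\int_0^t\Lambda E_\sigma.
\]

\subsection{The pressure}
\begin{prop}\label{p:pressure}
For $s_d<\sigma<\frac d2+1$ and $t\in[0,T]$ we have
\begin{align}
\|\partial p(t)\|_{H^{\sigma-1}}&\lesssim\cI_\sigma(t),\label{p1}\\
\|\partial p\|_{L^2C^\alpha}&\lesssim\sup_{[0,T]}E_s,\label{p2}\\
\|\partial p(t)\|_{H^2}&\lesssim\cI_3(t)+\Lambda(t)E_2(t).\label{p3}
\end{align}
\end{prop}

\begin{proof}
The corrector satisfies these bounds. Indeed, $\sigma-1<\frac74$ and $H^s\subset C^\alpha$, so Lemma~\ref{l:psi} gives
\[
\|\partial\psi\|_{H^{\sigma-1}}\lesssim1,\qquad\|\partial\psi\|_{C^\alpha}\lesssim E_s,\qquad\|\partial\psi\|_{H^2}\lesssim E_2.
\]
It is thus enough to prove the bounds for each $z=\chi q$. We treat a boundary cutoff. For the interior cutoff the proof is the same without the reflection, and in Step 3 every index $\nu$ is allowed. Set $\kappa=s-1-\alpha$, so that $\kappa>s_d-1$. Note also that $\cI_s(T)\lesssim\sup E_s$ by \eqref{H}.

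\smallskip
\textit{Step 1: proof of \eqref{p1} and \eqref{p2} for $d=2$.} We apply Proposition~\ref{p:linear} to $f=\tilde z$, with $\beta=\sigma-1\in(\frac56,1)$. The components of $\partial\tilde z$ are even, except for $\partial_1\tilde z$, which is odd with zero trace. By Lemma~\ref{l:reflect}, \eqref{S1} and the facts on reflections in Section~\ref{s:spaces},
\[
\|\partial\tilde z(0)\|_{H^\beta(\R^2)}\lesssim E_\sigma(0),\qquad\|\tilde L\tilde z\|_{H^\beta(\R^2)}\lesssim\Lambda E_\sigma.
\]
So \eqref{energy} gives \eqref{p1}. For $\sigma=s$ we have $\beta-\kappa=\alpha$, and \eqref{strich} gives \eqref{p2}.

\smallskip
\textit{Step 2: proof of \eqref{p1} and \eqref{p2} for $d=3$.} We apply Proposition~\ref{p:linear} to $f=\partial_k\tilde z\in X_2(\R^3)$, for $1\le k\le3$, with $\beta=\sigma-2\in(\frac16,\frac12)$. Differentiating the reflected equation, we get
\[
\tilde L\partial_k\tilde z=\partial_k\widetilde{Lz}+(\partial_k\tilde b^{i\nu})\,\partial_i\partial_\nu\tilde z.
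\]
The right-hand side may jump across the wall. However, it is an $L^2$ function, odd for $k=1$ and even otherwise, and it equals $L\partial_kz$ on $\R^3_+$. Since $\beta<\frac12$, both reflections are bounded on $H^\beta$. By \eqref{S1} and \eqref{S2},
\[
\|\partial\partial_k\tilde z(0)\|_{H^\beta(\R^3)}\lesssim E_\sigma(0),\qquad\|\tilde L\partial_k\tilde z\|_{H^\beta(\R^3)}\lesssim\Lambda E_\sigma.
\]
Hence $\|\nabla\partial\tilde z(t)\|_{H^{\sigma-2}}\lesssim\cI_\sigma(t)$. For $\sigma=s$ we have $\beta-\kappa=\alpha-1$, and so
\[
\|\nabla\partial\tilde z\|_{L^2C_*^{\alpha-1}}\lesssim\cI_s(T).
\]
The low frequencies are controlled by $\|\partial\tilde z\|_{L^2}\lesssim E_{7/4}\lesssim1$. This gives \eqref{p1} and \eqref{p2}.

\smallskip
\textit{Step 3: proof of \eqref{p3}.} For $\nu\neq1$, the function $\partial_\nu z\in X_2(\R^d_+)$ satisfies the homogeneous Neumann condition. We apply Lemma~\ref{l:reflect} to it, and then \eqref{energy} with $\beta=1$. By \eqref{S2} and \eqref{S3},
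\[
\|\partial\partial_\nu z(t)\|_{H^1}\lesssim\cI_3(t)\qquad\text{for }\nu\ne1.
\]
The only second derivative left out is $\partial_1^2z$, and we recover it from
\[
b^{11}\partial_1^2z=\partial_t^2z-\sum_{(i,\nu)\neq(1,1)}b^{i\nu}\partial_i\partial_\nu z-Lz.
\]
By \eqref{structure}, \eqref{H} and \eqref{P3}, multiplication by $1/b^{11}$ or by $b^{i\nu}$ is bounded on $H^1$. Using \eqref{S1} with $\sigma=2$, we conclude that $\|\partial_1^2z\|_{H^1}\lesssim\cI_3+\Lambda E_2$.
\end{proof}

\subsection{Sobolev norms}
We prove \eqref{apriori1}. Let $\sigma\in(s_d,\frac d2+1)\cup\{3\}$. We first claim that
\begin{equation}\label{Ysob}
\|Y(t)\|_{H^{\sigma-1}}\lesssim\cI_\sigma(t).
\end{equation}
By \eqref{transport} we have $D_tY\in\cM_2'$, so $\|D_tY\|_{H^{\sigma-1}}\lesssim\Lambda E_\sigma$. If $\sigma<2$, the claim follows from Lemma~\ref{l:transport}. If $\sigma>2$, we write
\[
D_t\partial_kY=\partial_kD_tY-\partial_ku\cdot\nabla Y.
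\]
By \eqref{P2}, the right-hand side is $O(\Lambda E_\sigma)$ in $H^{\sigma-2}$. We then apply Lemma~\ref{l:transport} to $\nabla Y$ with $\beta=\sigma-2$, and use $\|Y\|_{L^2}\lesssim1$.

The divergence is given by
\begin{equation}\label{div}
\diver u=-a\,(\partial_tp+u\cdot\nabla p).
\end{equation}
Suppose first that $\sigma<\frac d2+1$. Then \eqref{P3} and \eqref{H} give $\|\diver u\|_{H^{\sigma-1}}\lesssim\|\partial p\|_{H^{\sigma-1}}$. Combining this with \eqref{dc1}, \eqref{p1} and \eqref{Ysob}, we obtain $E_\sigma(t)\lesssim\cI_\sigma(t)$.

If $\sigma=3$, then \eqref{P1} gives $\|\diver u\|_{H^2}\lesssim\|\partial p\|_{H^2}+\Lambda E_2$. By \eqref{dc1}, \eqref{p3} and \eqref{Ysob}, we get $E_3\lesssim\cI_3+\Lambda E_2$. Sobolev embedding and interpolation between $H^{7/4}$ and $H^3$ yield
\[
\Lambda E_2\lesssim E_{21/8}\,E_2\lesssim E_3^{\frac7{10}}E_3^{\frac15}=E_3^{\frac9{10}}.
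\]
By Young's inequality this term can be absorbed, and again $E_3(t)\lesssim\cI_3(t)$.

In both cases \eqref{apriori1} follows from Gronwall's inequality and \eqref{H}.

\subsection{H\"older norms}
We prove \eqref{apriori2}, and we now let the constants depend on $M'$. All the H\"older norms below are finite, since $U\in X_3$ and $\alpha<\frac12$. By \eqref{apriori1} and \eqref{p2},
\[
\|U\|_{L^\infty C^\alpha}+\|\partial p\|_{L^2C^\alpha}\lesssim1.
\]
By \eqref{transport} we have $|D_tY|\lesssim\Lambda|Y|$, so $Y$ is bounded in $L^\infty$, uniformly in time. The equations, together with \eqref{dc2} and \eqref{div}, give
\begin{equation}\label{hold}
\|\partial U\|_{C^\alpha}\lesssim\|\nabla U\|_{C^\alpha}\lesssim1+\|Y\|_{C^\alpha}+\|\partial p\|_{C^\alpha}.
\end{equation}
Using once more the bilinear structure of \eqref{transport}, we obtain
\[
\|D_tY\|_{C^\alpha}\lesssim\Lambda\|Y\|_{C^\alpha}+\|Y\|_{L^\infty}\|\nabla U\|_{C^\alpha}\lesssim1+\Lambda\|Y\|_{C^\alpha}+\|\partial p\|_{C^\alpha}.
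\]
Lemma~\ref{l:transport} and Gronwall's inequality give $\|Y\|_{L^\infty C^\alpha}\lesssim1$. Then \eqref{hold} gives $\|\partial U\|_{L^2C^\alpha}\lesssim1$. This completes the proof of Theorem~\ref{t:apriori}, and with it those of Theorem~\ref{t:main} and Corollary~\ref{c:cont}.\qed

\section{Final comments}\label{s:final}

\subsection{Comparison with earlier work}
Theorem~\ref{t:main} cannot be obtained by reflecting the flow and applying \cite{DLMS,Wa,AZ,Zh}. Even for a flat wall, the reflected tangential velocity has a kink unless its normal derivative vanishes on the wall. It then fails to belong to $H^{3/2}$, and the reflected vorticity jumps. For a curved wall the pressure has a kink as well. In our proof the velocity is reflected only as a coefficient, and all its Sobolev and H\"older norms are estimated inside $\Omega$.

Burq and Schippa \cite{BuS} also combine a reflection with Tataru's estimates. Their nonlinear theorem is two-dimensional and concerns small data whose electric field vanishes on the boundary, so that the compatibility conditions become linear. Here the data are large, the second condition in \eqref{comp} is nonlinear, and in three dimensions $s$ lies above the range in which a general Lipschitz metric propagates regularity.

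\subsection{The exponents}
We do not claim that $s_2$ and $s_3$ are optimal. They coincide with Tataru's exponents in the whole space, so at that level of the theory the wall costs nothing. They also match the linear theory in general domains. For smooth time-independent metrics, the Strichartz estimates of \cite{BSS} hold when $\frac3\fp+\frac{d-1}\fq\le\frac{d-1}2$, and as $\fq\to\infty$ they require $s_d-1$ derivatives.

Without a boundary, the exponents $2$ and $\frac74$ are reached under stronger assumptions on the vorticity than ours. We do not know whether this is possible in a general domain. To get there by Strichartz estimates, one would first have to improve on the $L^\infty$ bounds that follow from \cite{BSS}.

\end{document}
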